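# Finite weak factorisation for commutators, and sums of two Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hytönen characterised the $L^p\to L^q$ boundedness of commutators $[b,T]$ of non-degenerate Calderón–Zygmund operators. For standard kernels we strengthen his lower bound to an inequality that tests $[b,T]$ on a bounded number of functions, chosen independently of $b$. It follows that the infinite series in the weak factorisation of $L^s$ and $H^s$ can be replaced by a sum of bounded length. For the Jacobian we obtain the optimal length: every real function in $H^1(\mathbb R^d)$ or $L^s(\mathbb R^d)$, $1<s<\infty$, is a sum of two Jacobians, with the natural norm bound.

## 1. Introduction

### 1.1. Setting and previous results

A *Calderón–Zygmund operator* $T$ is bounded on $L^2(\mathbb R^d)$ and is given, off the support of its argument, by a kernel $K$ with $|K(x,y)|\le C|x-y|^{-d}$ and
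$$|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\le \frac{C|x-x'|^\delta}{|x-y|^{d+\delta}}\qquad\text{for }|x-x'|\le\tfrac12|x-y|,$$
where $0<\delta\le1$. We write $\langle f,g\rangle=\int fg$, and $T^*$ for the transpose. The non-degeneracy condition is that, for some $c_0>0$,
$$\text{for all }x\in\mathbb R^d\text{ and }\varrho>0\text{ there is }y\text{ with }|x-y|\ge\varrho\text{ and }|K(x,y)|\ge c_0\varrho^{-d}.\tag{ND}$$

For $1<p,q<\infty$ put
$$\frac1s=\frac1p+\frac1{q'},\qquad X=\begin{cases}\mathrm{BMO},&p=q,\\ \dot C^{0,\alpha}\text{ with }\alpha=d(1/p-1/q),&p<q,\\ L^r+\mathbb C\text{ with }1/r=1/q-1/p,&p>q.\end{cases}$$
Completing work of Coifman–Rochberg–Weiss [CRW], Janson [Ja] and others, Hytönen [H, Theorem 1.0.1] proved the following. If $T$ or $T^*$ satisfies (ND), then $[b,T]:L^p\to L^q$ is bounded if and only if $b\in X$, and
$$\|[b,T]\|_{L^p\to L^q}\approx\|b\|_X .\tag{1.1}$$
(He assumes (ND) for $T^*$; the other case follows by transposition.) If $s<d/(d+1)$, then $X$ contains only constants, so we assume $s\ge d/(d+1)$.

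Let $\mathcal H^s$ denote $L^s$ for $s>1$ and the real-variable Hardy space for $s\le1$. Put
$$\Pi(g,h)=g\,Th-h\,T^*g,\qquad g\in L^{q'},\ h\in L^p .$$
For $s<1$ this means the distribution $b\mapsto\langle[b,T]h,g\rangle$. For $s\ge1$, the lower bound in (1.1) is equivalent to *weak factorisation*: every $f\in\mathcal H^s$ is an infinite series $\sum_i\Pi(g_i,h_i)$ with $\sum_i\|g_i\|_{q'}\|h_i\|_p\lesssim\|f\|_{\mathcal H^s}$. For $s<1$, such series go back to Uchiyama [U].

Later work extends (1.1) to compactness [HLTY], to two weights [HOS, HLS], and to iterated commutators with complex symbols [LL]. These results do not bound the number of terms in a factorisation. For the Hilbert transform, a finite factorisation follows from complex analysis. To my knowledge none was known for general $T$, even when $p=q=2$.

The situation for the Jacobian $Ju=\det\nabla u$ is similar. Every real $f\in\mathcal H^s$ is an infinite series of Jacobians of maps in $\dot W^{1,ds}$, by [CLMS] for $s=1$ and [H, Theorem 3.2.1] for $s>1$. The recent preprint [NJ] shows that a single Jacobian does not suffice for any $s\ge1$. This answers a question of [CLMS] and disproves a conjecture of Iwaniec. Earlier, Guerra, Koch and Lindberg [GKL, §2] had discussed disproving the a priori estimate for $Ju+Jv=f$ as a possible route to that result. We show that this estimate is true.

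### 1.2. New results

Write $\langle f\rangle_Q$ for the average over a cube $Q$, and set
$$\operatorname{osc}_Qb=\big\langle|b-\langle b\rangle_Q|\big\rangle_Q,\qquad \mathcal M_b\phi(x)=\sup_{Q\ni x}\ \langle|\phi|\rangle_Q\operatorname{osc}_Qb .$$

**Theorem A (finite testing).** *Let $T$ satisfy (ND), and let $1<p,q<\infty$ with $s\ge d/(d+1)$. There are $N$ and $C$, depending only on $d,p,q,T$, with the following property. For every $\phi\in L^p$ there are $h_1,\dots,h_N$ with $\|h_i\|_p\le\|\phi\|_p$ such that*
$$\|\mathcal M_b\phi\|_q\le C\sum_{i=1}^N\|[b,T]h_i\|_q\qquad\text{for all }b\in X .$$

Taking the supremum over $\phi$ gives the lower bound in (1.1): use $\phi=|Q|^{-1/p}1_Q$ if $p\le q$, and Lemma 2.2 if $p>q$. The new point is that the same $N$ functions work for all $b$. This gives the next theorem.

**Theorem B (finite factorisation).** *Let $T$ or $T^*$ satisfy (ND), and let $p,q,s$ be as above. There are $N$ and $C$, depending only on $d,p,q,T$, such that every $f\in\mathcal H^s$ can be written as*
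$$f=\sum_{i=1}^N\big(g_i\,Th_i-h_i\,T^*g_i\big),\qquad\sum_{i=1}^N\|g_i\|_{q'}\|h_i\|_p\le C\|f\|_{\mathcal H^s}.$$

**Theorem C (two Jacobians).** *Let $d\ge2$, let $r_1,\dots,r_d\in(1,\infty)$, and suppose that $1/s:=\sum_i1/r_i<1+1/d$. For every real $f\in\mathcal H^s$ there are $u,v:\mathbb R^d\to\mathbb R^d$ with*
$$f=Ju+Jv,\qquad\|\nabla u_i\|_{r_i}+\|\nabla v_i\|_{r_i}\le C\|f\|_{\mathcal H^s}^{s/r_i}\quad(1\le i\le d).$$
*Here $C$ depends only on $d$ and the $r_i$. The equation holds almost everywhere if $s\ge1$, and with distributional Jacobians if $s<1$.*

Take $r_i=ds$. Since $J$ maps $\dot W^{1,ds}$ into $\mathcal H^s$ [CLMS], we get, for real scalars,
$$\mathcal H^s=J(\dot W^{1,ds})+J(\dot W^{1,ds}),\qquad1\le s<\infty .$$
By [NJ], the number two is optimal here. That preprint is used only for this optimality statement.

**Scope.** Hytönen's lower bound also covers rough homogeneous kernels and weaker moduli of continuity. Theorems A and B are proved here only for Hölder continuous kernels. I do not know the least possible $N$ in them.

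**Borrowed ideas.** Merging many bumps into finitely many functions by colouring comes from the embedding theorems of Assouad [As] and Semmes [Se]. Lemma 2.1 uses Davis's idea of translating the dyadic grid at random [Da]. Lemma 3.2 uses Hytönen's approximate weak factorisation. The iteration in Lemma 4.2 is in the spirit of Alberti's Lusin-type theorem [Al].

## 2. Preliminaries, and Theorem B from Theorem A

Cubes are axis-parallel, with centre $x_Q$ and side $\ell_Q$. We write $M$ for the uncentred maximal operator over cubes, $M_af=(M|f|^a)^{1/a}$, and $\langle f\rangle_{a,Q}=\langle|f|^a\rangle_Q^{1/a}$. We use two standard estimates. If $Q_0\subset\dots\subset Q_m$ and $\ell_{Q_{i+1}}\le2\ell_{Q_i}$, then
$$\big\langle|b-\langle b\rangle_{Q_m}|\big\rangle_{Q_0}\lesssim\sum_{i=0}^m\operatorname{osc}_{Q_i}b.\tag{2.1}$$
Also,
$$|K(x,y)-K(x_Q,y)|\lesssim\ell_Q^\delta|y-x_Q|^{-d-\delta}\qquad(x\in Q,\ y\notin2Q).\tag{2.2}$$

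An *elementary function* is a bounded $f$ with $\int f=0$, together with a cube $Q_0$ outside which it vanishes. Its maximal function is $f^*=\sup_S|\langle f\rangle_S|1_S$, where $S$ runs over the dyadic subcubes of $Q_0$.

**Lemma 2.1.** *Let $s\ge d/(d+1)$. Every $f\in\mathcal H^s$ is a limit in $\mathcal H^s$ of elementary functions $g$ with $\|g^*\|_s\lesssim\|f\|_{\mathcal H^s}$. They can be taken real if $f$ is real.*

*Proof.* For $s>1$, elementary functions are dense in $L^s$, and $g^*\le Mg$.

For $s\le1$, let $g=\sum_jc_ja_j$ be a finite partial sum of an atomic decomposition of $f$ [St, Chapter III]. Thus $|a_j|\le1_{Q_j}$, $\int a_j=0$ and $\sum_j|c_j|^s|Q_j|\lesssim\|f\|^s_{\mathcal H^s}$. Choose $\ell$ so that all the $Q_j$ lie in $(-\ell/4,\ell/4)^d$. Let $Q_0$ have side $\ell$ and a centre uniformly distributed in that set.

Dyadic cubes smaller than $Q_j$ contribute at most $1_{3Q_j}$ to $a_j^*$. Consider a generation $k$ with $\tau_k:=2^k\ell_{Q_j}/\ell\le1$. The conditional expectation of $a_j$ on this generation vanishes unless $Q_j$ meets two of its cubes, which has probability $O(\tau_k)$. In any case, the $s$-th power of its $L^s$ quasi-norm is $O(\tau_k^{ds-d}|Q_j|)$. Since $1+ds-d>0$, summing over $k$ gives $\mathbb E\|a_j^*\|_s^s\lesssim|Q_j|$. Hence $\mathbb E\|g^*\|_s^s\lesssim\|f\|^s_{\mathcal H^s}$, and some choice of $Q_0$ works. ∎

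Let $f$ be elementary, $Q$ a dyadic subcube of $Q_0$, and $\lambda\ge|\langle f\rangle_Q|$. Let $\mathcal C(Q,\lambda)$ consist of the maximal dyadic cubes $S\subseteq Q$ that have a child $S'$ with $|\langle f\rangle_{S'}|>\lambda$. Define $f^{Q,\lambda}$ on $Q$ by replacing $f$ with its average on each of these cubes. Maximality and Lebesgue differentiation give
$$|f^{Q,\lambda}|\le\lambda\ \text{ a.e.},\qquad\sum_{S\in\mathcal C(Q,\lambda)}|S|\le2^d\,|Q\cap\{f^*>\lambda\}|.\tag{2.3}$$

**Lemma 2.2.** *If $\|f\|_{\mathcal H^s}\le1$, there is $\phi\ge0$ with $\|\phi\|_p\lesssim1$ such that $|\langle f,b\rangle|\lesssim\|\mathcal M_b\phi\|_q$ for all $b\in C_c^\infty$. If $s>1$, this holds for all $b\in L^{s'}$.*

*Proof.* First let $f$ be elementary. For $k\in\mathbb Z$, let $\Omega_k$ be the union of $\mathcal C_k=\mathcal C(Q_0,2^k)$, and put
$$\phi=\sum_k2^{ks/p}1_{\Omega_k},\qquad g=\sum_k2^{ks/q'}1_{\Omega_k}.$$
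The sets $\Omega_k$ decrease, so $\|\phi\|_p^p+\|g\|_{q'}^{q'}\lesssim\sum_k2^{ks}|\Omega_k|\lesssim\|f^*\|_s^s$.

We have $f=\sum_k(f^{Q_0,2^{k+1}}-f^{Q_0,2^k})$ uniformly. The $k$-th term is bounded by $3\cdot2^k$, vanishes off $\Omega_k$, and has integral zero on each cube of $\mathcal C_k$. Since $s/p+s/q'=1$,
$$|\langle f,b\rangle|\le3\sum_k2^k\sum_{S\in\mathcal C_k}|S|\operatorname{osc}_Sb\le3\int g\,\mathcal M_b\phi .$$

For general $f$, repeated use of Lemma 2.1 gives $f=\sum_nf_n$ in $\mathcal H^s$, with $f_n$ elementary and $\|f_n^*\|_s\lesssim2^{-n}$. Add the corresponding functions $\phi_n$, add the $g_n$, and use Hölder's inequality. ∎

*Proof of Theorem B from Theorem A.* Replacing $(T,p,q)$ by $(T^*,q',p')$ leaves the assertion unchanged, so we may assume that $T$ satisfies (ND). Let $\|f\|_{\mathcal H^s}=1$. Lemma 2.2 and Theorem A give $h_1,\dots,h_N$ with $\|h_i\|_p\lesssim1$ and
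$$|\langle f,b\rangle|\lesssim\sum_i\|[b,T]h_i\|_q\qquad(b\in C_c^\infty).$$
So $([b,T]h_i)_{i=1}^N\mapsto\langle f,b\rangle$ is a well-defined bounded functional on a subspace of $(L^q)^N$. By the Hahn–Banach theorem there are $g_i$ with $\|g_i\|_{q'}\lesssim1$ and $\langle f,b\rangle=\sum_i\langle[b,T]h_i,g_i\rangle$ for all $b\in C_c^\infty$. This says that $f=\sum_i\Pi(g_i,h_i)$. ∎

## 3. Proof of Theorem A

We majorise $\phi$ by a weight built from stopping cubes. Each stopping cube gets finitely many test functions that detect the oscillation of $b$ near it. We then merge these into $N$ functions and show that they barely interfere.

Fix $\gamma=\delta/2$ and exponents
$$1<a_0<a<t<t_1<p,\qquad a<q.$$
Unless indicated otherwise, constants depend only on these exponents and on $d,T$. Let $\mathcal D$ be the standard dyadic grid, and let $\hat P$ be the parent of $P$.

### 3.1. The weight

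Suppose that for each $P\in\mathcal D$ we are given $\zeta_P\ge0$ with $\int\zeta_P\le|P|$. These functions will be chosen in §3.4, and **no constant in this subsection depends on them**. Put
$$\rho_P=1+(M\zeta_P)^{1/(4p)},\qquad\omega_P(x)=\rho_P(x)\Big(1+\frac{|x-x_P|}{\ell_P}\Big)^{-d-\gamma}.$$
The Coifman–Rochberg theorem [CR] states that $\langle(M\zeta)^\theta\rangle_Q\lesssim\inf_Q(M\zeta)^\theta$ for $0<\theta<1$. Together with Kolmogorov's inequality, it gives
$$\langle\omega_P\rangle_{t,Q}\lesssim\inf_Q\omega_P\quad\text{if }\ell_Q\le\ell_P,\qquad\langle\rho_P\rangle_{2p,Q}\lesssim1\quad\text{if }\ell_Q\ge\ell_P.\tag{3.1}$$
For $g\ge0$, the second estimate yields
$$\int\omega_Pg\lesssim|P|\sum_{j\ge0}2^{-j\gamma}\langle g\rangle_{(2p)',2^jP}\lesssim\int_PM_{(2p)'}g .$$
By duality, for $c_P\ge0$ and $z\in\{t,p\}$,
$$\Big\|\sum_Pc_P\omega_P\Big\|_z\lesssim\Big\|\sum_Pc_P1_P\Big\|_z.\tag{3.2}$$

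**Lemma 3.1.** *Let $0\ne\phi\in L^p$. There are numbers $\lambda_P\in2^{\mathbb Z}$, $P\in\mathcal D$, with $\lambda_P\ge\lambda_{\hat P}$, such that*
$$\mathcal S=\{P:\lambda_P>\lambda_{\hat P}\}\qquad\text{and}\qquad w=\sum_{P\in\mathcal S}\lambda_P\omega_P$$
*have the following properties.*

1. *Every $P_0\in\mathcal D$ is contained in some $P\in\mathcal S$ with $\lambda_P=\lambda_{P_0}$.*
2. *$|\phi|\lesssim w$ a.e., and $\|w\|_p\lesssim\|\phi\|_p$.*
3. *$\langle w\rangle_{t,Q}\lesssim\inf_Qw$ for every cube $Q$, and $\langle w\rangle_P\approx\lambda_P$ for every $P\in\mathcal D$.*

*Proof.* Let $F=M_{t_1}\phi$. Then $\|F\|_p\lesssim\|\phi\|_p$ and $0<\langle F\rangle_{t,Q}\lesssim\inf_QF$ for all cubes $Q$.

*A finite construction.* Fix $n$ and a small $\eta>0$. Consider the dyadic cubes in $[-2^n,2^n)^d$ with sides between $2^{-n}$ and $2^n$. We define numbers $\lambda_P$ and a family $\mathcal S_n$ one generation at a time, starting with the largest cubes. For any cube $Q$, put
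$$W(Q)=\inf_Q\Big(F+\eta\sum_{P\in\mathcal S_n,\ \ell_P>\ell_Q}\lambda_P\omega_P\Big).$$
Let $\lambda_P$ be the power of two with $\lambda_P\le W(P)<2\lambda_P$. Put $P$ in $\mathcal S_n$ if $\ell_P=2^n$ or $\lambda_P>\lambda_{\hat P}$. This is a valid recursion, because $W(P)$ involves only larger cubes. Note that $W(Q')\le W(Q)$ when $Q\subset Q'$.

Let $w_j=\sum\lambda_P\omega_P$ and $v_j=\sum\lambda_P1_P$, both summed over the members of $\mathcal S_n$ in the first $j$ generations; thus $w_0=0$. Along a nested chain in $\mathcal S_n$, the numbers $\lambda_P$ at least double at each step. Therefore
$$v_j\le2(F+\eta w_{j-1}).\tag{3.3}$$
By (3.2),
$$\|w_j\|_p\le C(\|F\|_p+\eta\|w_{j-1}\|_p).\tag{3.4}$$

Next let $A_j=\sup_Q\langle w_j\rangle_{t,Q}/W(Q)$, and fix $Q$. By (3.3),
$$\langle v_j\rangle_{t,Q'}\lesssim(1+\eta A_{j-1})W(Q)\qquad\text{for all }Q'\supset Q.$$
We split the cubes $P$ that contribute to $\langle w_j\rangle_{t,Q}$ into three groups.

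- Those with $\ell_P>\ell_Q$ contribute $\lesssim W(Q)/\eta$, by (3.1).
- Those with $\ell_P\le\ell_Q$ and $x_P\in2Q$ contribute $\lesssim\langle v_j\rangle_{t,3Q}$, by (3.2).
- If $\ell_P\le\ell_Q$ and $x_P\in2^{i+1}Q\setminus2^iQ$ with $i\ge1$, then (3.1) gives $\langle\omega_P\rangle_{t,Q}\lesssim2^{-i\gamma}|P|/|2^iQ|$. These cubes contribute $\lesssim\sum_i2^{-i\gamma}\langle v_j\rangle_{2^{i+2}Q}$.

Hence
$$A_j\le C(\eta^{-1}+1+\eta A_{j-1}).\tag{3.5}$$
Fix $\eta$ so that $C\eta\le\frac12$ in (3.4) and (3.5). By induction on $j$, the full sum $w^{(n)}=\sum_{\mathcal S_n}\lambda_P\omega_P$ satisfies, uniformly in $n$,
$$\|w^{(n)}\|_p\lesssim\|\phi\|_p,\qquad\langle w^{(n)}\rangle_{t,3P}\lesssim W(3P)\le W(P)<2\lambda_P .$$

*The limit.* For fixed $P$ and large $n$,
$$\tfrac12\inf_PF\le\lambda_P\le\inf_P(F+\eta w^{(n)})\lesssim|P|^{-1/p}\|\phi\|_p .$$
So along a diagonal subsequence each $\lambda_P$ is eventually constant. Use these limiting values. They tend to zero along the ancestors of any cube, which gives (1). In turn, (1) gives $\lambda_P\lesssim\inf_Pw$ for all $P\in\mathcal D$.

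Since $w\le\liminf w^{(n)}$, Fatou's lemma gives $\|w\|_p\lesssim\|\phi\|_p$ and $\langle w\rangle_{t,3P}\lesssim\lambda_P$. Given $x\in Q$, take a dyadic $P\ni x$ with $\ell_Q\le\ell_P<2\ell_Q$. Then $Q\subset3P$, so $\langle w\rangle_{t,Q}\lesssim\lambda_P\lesssim w(x)$. This proves (3). Finally, $\langle|\phi|\rangle_P\le\inf_PF\lesssim\inf_Pw$, which completes (2). ∎

Property (3) implies
$$\langle w\rangle_{Q'}\lesssim\langle w\rangle_Q\lesssim(|Q'|/|Q|)^{1/t}\langle w\rangle_{Q'}\qquad(Q\subset Q').\tag{3.6}$$

### 3.2. Test functions for one cube

We use Hytönen's approximate weak factorisation [H, Lemma 2.3.3], applied to $T^*$, in the following form.

**(AWF)** *For each $\kappa>0$ there is $A\ge1$ such that every bounded $f$ with integral zero, supported in a cube $Q$, can be written as $f=\Pi(g_1,h_1)+\Pi(g_2,h_2)+\tilde f$, where*
$$|h_i|\le1_{AQ},\qquad|g_i|\le A\|f\|_\infty1_{AQ},\qquad|\tilde f|\le\kappa\|f\|_\infty1_Q,\qquad\int\tilde f=0.$$

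**Lemma 3.2.** *For every $\varepsilon>0$ there are $n_0$, $R\ge2$ and $C_\varepsilon$ with the following property. Each cube $P$ has functions $\psi_{P,1},\dots,\psi_{P,n_0}$ with $|\psi_{P,\nu}|\le1_{RP}$ and $\int\psi_{P,\nu}=0$ such that, for all $b\in X$ and all cubes $Q\subset2P$,*
$$\operatorname{osc}_Qb\le C_\varepsilon\sum_\nu\Big(\operatorname{osc}_Q([b,T]\psi_{P,\nu})+\operatorname{osc}_{RP}([b,T]\psi_{P,\nu})\Big)+\varepsilon\,\mathcal E(Q),$$
*where*
$$\mathcal E(Q)=\sup_{Q'\supseteq Q}\ \min\{1,|P|/|Q'|\}^{1/t}\operatorname{osc}_{Q'}b .$$

*Proof.* The hypotheses on $T$ are invariant under dilation, so assume $\ell_P=1$.

*Step 1: small cubes.* Apply (ND) at $x_P$ with a large fixed $\varrho$, and let $P'$ be the unit cube centred at the resulting point. The size bound on $K$ shows that this point is at distance $\approx\varrho$ from $x_P$. By smoothness, $|T1_{P'}|\ge\frac34c_0\varrho^{-d}$ on $2P$. Let $P''$ be a unit cube at a much larger fixed distance, and put $\psi=1_{P'}-1_{P''}$. Then $\int\psi=0$, $|T\psi|\gtrsim1$ on $2P$, and $\psi$ is supported in $R_0P\setminus4P$ for a fixed $R_0$. This is our first test function.

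Write $G=[b,T]\psi$. For $x\in Q\subset2P$,
$$G(x)=b(x)T\psi(x_Q)-\int b(y)K(x_Q,y)\psi(y)\,dy+\int(b(x)-b(y))\big(K(x,y)-K(x_Q,y)\big)\psi(y)\,dy .$$
The middle term is constant in $x$. By (2.2),
$$\operatorname{osc}_Qb\lesssim\operatorname{osc}_QG+\ell_Q^\delta\Big(\big\langle|b-\langle b\rangle_{R_0P}|\big\rangle_Q+\operatorname{osc}_{R_0P}b\Big).\tag{3.7}$$
By (2.1), the last term is $\lesssim\ell_Q^\delta\log(4/\ell_Q)\,\mathcal E(Q)$. This proves the lemma when $\ell_Q\le\tau$, for some $\tau=\tau(\varepsilon)>0$.

*Step 2: reduction to finitely many averages.* If $\ell_Q>\tau$, then $\operatorname{osc}_Qb\lesssim\tau^{-d}\operatorname{osc}_{2P}b$ and $\mathcal E(2P)\le\mathcal E(Q)$. So it suffices to treat $Q=2P$, with an arbitrarily small multiple of $\mathcal E:=\mathcal E(2P)$ as the error.

Divide $2P$ into $n^d$ equal cubes $S$. Averaging (3.7) over them gives
$$\operatorname{osc}_{2P}b\lesssim\operatorname{osc}_{2P}G+n^{-\delta}\mathcal E+\max_S|\langle b,f_S\rangle|,\qquad f_S=\frac{1_S}{|S|}-\frac{1_{2P}}{|2P|}.$$
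Fix $n$ large. Apply (AWF) on $2P$ to each $f_S$. The remainder contributes $\lesssim\kappa n^d\mathcal E$; fix $\kappa$ to make this small. It remains to estimate $2n^d$ terms $\langle[b,T]h,g\rangle$. Here $g$ and $h$ are bounded, supported in $2AP$, and independent of $b$.

*Step 3: making the integrals vanish.* Constants may now depend on $n$ and $A$, but not on the large number $R$. Let $H_\pm$ be the cubes of side $R/10$ centred at $x_P\pm(R/3)e_1$, and set
$$h'=\frac{\int h}{|H_+|}1_{H_+},\qquad g'=\frac{\int g}{|H_-|}1_{H_-}.$$
For large $R$ we have $|h-h'|\le1_{RP}$, and we take $h-h'$ as a test function. Since $g-g'$ has integral zero,
$$|\langle[b,T](h-h'),g-g'\rangle|\lesssim R^d\operatorname{osc}_{RP}([b,T](h-h')).$$
This pairing differs from $\langle[b,T]h,g\rangle$ by three terms. In each, the two functions have supports at distance $\gtrsim R$. By the size bound on $K$ and (2.1), each term is
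$$\lesssim R^{-d}\Big(\big\langle|b-\langle b\rangle_{RP}|\big\rangle_{2AP}+\operatorname{osc}_{RP}b\Big)\lesssim R^{-d+d/t}\,\mathcal E .$$
Since $t>1$, a large $R$ finishes the proof. ∎

### 3.3. An error estimate

Let $w$ be as in Lemma 3.1, let $b\in X$, and write $\mathcal M=\mathcal M_bw$. Then
$$\mathcal M\in L^q.\tag{3.8}$$
Indeed, $\mathcal M\lesssim\|b\|_XMw$ if $p=q$. If $p>q$, then $\mathcal M\le2M(b-c)Mw$, where $b-c\in L^r$. If $p<q$, then $\mathcal M$ is at most a multiple of the fractional maximal function of $w$ of order $\alpha$.

**Lemma 3.3.** *Let $\vartheta=1/a_0-1/a$. If $|e|+|Te|\le\sigma w$ with $0\le\sigma\le1$, then for every cube $Q$ and every $x\in Q$,*
$$\operatorname{osc}_Q([b,T]e)\lesssim M_a\mathcal M(x)\sum_{j\ge1}j2^{-j\delta}\langle\sigma\rangle_{2^jQ}^{\vartheta}.$$

*Proof.* The Lerner-type formula [H, Lemma 3.1.2] gives dyadic subcubes $S$ of $Q$, with pairwise disjoint subsets $E_S\subset S$ satisfying $|E_S|\ge|S|/2$, such that $|b-\langle b\rangle_Q|\lesssim\sum_S1_S\operatorname{osc}_Sb$ a.e. on $Q$. For $g\ge0$, Hölder's inequality and Lemma 3.1(3) then give
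$$\int_Q|b-\langle b\rangle_Q|wg\lesssim\sum_S|E_S|\langle w\rangle_S(\operatorname{osc}_Sb)\langle g\rangle_{t',S}\le\int_Q\mathcal M\,M_{t'}g .$$
As $t'<a'$, duality yields $\langle(b-\langle b\rangle_Q)w\rangle_{a,Q}\lesssim\langle\mathcal M\rangle_{a,Q}$.

Put $\beta=b-\langle b\rangle_Q$. Apply the last estimate on $2^jQ$, and use (2.1) and the first inequality in (3.6) to change the constant subtracted from $b$. This gives $\langle\beta w\rangle_{a,2^jQ}\lesssim jM_a\mathcal M(x)$ for $j\ge1$. By Hölder's inequality and $\sigma\le1$,
$$\langle\beta\sigma w\rangle_{a_0,2^jQ}\lesssim j\,\langle\sigma\rangle_{2^jQ}^\vartheta\,M_a\mathcal M(x).\tag{3.9}$$

On $Q$ we have
$$[b,T]e=\beta\,Te-T(\beta e1_{2Q})-\int_{(2Q)^c}K(\cdot,y)\beta(y)e(y)\,dy .$$
This holds for bounded $e$ of compact support. It extends to $e\in L^p$ by continuity in $L^1(Q)$, because $b\in L^z_{\rm loc}$ for some $z>p'$ and $(1+|y|)^{-d}b\in L^{p'}$.

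Since $T$ is bounded on $L^{a_0}$, the first two terms have oscillation $\lesssim\langle\beta\sigma w\rangle_{a_0,2Q}$. By (2.2), the third has oscillation $\lesssim\sum_{j\ge1}2^{-j\delta}\langle|\beta|\sigma w\rangle_{2^jQ}$. Now apply (3.9). ∎

### 3.4. Colouring and conclusion

We may assume $\phi\neq0$. Let $\varepsilon>0$ be small, and take the functions $\psi_{P,\nu}$ of Lemma 3.2. Put
$$\zeta_P=c_\varepsilon\sum_\nu|T\psi_{P,\nu}|^{8p},$$
with $c_\varepsilon>0$ so small that $\int\zeta_P\le|P|$ for all $P$. Then $|T\psi_{P,\nu}|\le C_\varepsilon\rho_P^{1/2}$ a.e. Outside $2RP$ we can also use the cancellation of $\psi_{P,\nu}$. Altogether,
$$|\psi_{P,\nu}|+|T\psi_{P,\nu}|\le C_\varepsilon\tilde\omega_P,\qquad\tilde\omega_P(x):=\rho_P(x)^{1/2}\Big(1+\frac{|x-x_P|}{\ell_P}\Big)^{-d-\delta}\le\omega_P(x).\tag{3.10}$$
Apply Lemma 3.1 with these $\zeta_P$. Its constants do not depend on $\varepsilon$.

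*The colouring.* Let $D\ge R$ be large. We colour $\mathcal S$ with a number of colours bounded in terms of $D$, so that distinct cubes $P,P'$ of the same colour satisfy one of the following:

- $\lambda_P=\lambda_{P'}$ and $DP\cap DP'=\emptyset$;
- the larger of $\lambda_P,\lambda_{P'}$ is at least $D^{d+2}$ times the smaller.

To do this, consider the cubes of $\mathcal S$ with a given value $\lambda_P=\lambda$. They are disjoint, and they have finite total measure because $w\in L^p$. So they can be listed in order of non-increasing size. If $P'$ precedes $P$ and $DP'$ meets $DP$, then $\omega_{P'}\gtrsim D^{-d-\gamma}$ on $P$. Since $\langle w\rangle_P\lesssim\lambda$, there are $O(D^{d+\gamma})$ such $P'$. A greedy colouring therefore needs $O(D^{d+\gamma})$ colours. Finally, refine the colours by the residue of $\log_2\lambda_P$ modulo $\lceil(d+2)\log_2D\rceil$.

For each colour $c$ and each $\nu\le n_0$, define
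$$h_{c,\nu}=\sum_{P\in\mathcal S\text{ of colour }c}\lambda_P\psi_{P,\nu}.$$
By (3.10), the series is dominated by $C_\varepsilon w$. So it converges in $L^p$, and $\|h_{c,\nu}\|_p\le C_\varepsilon\|\phi\|_p$. These functions do not depend on $b$.

*The interference is small.* Fix $P\in\mathcal S$ of colour $c$, and put $e_\nu=h_{c,\nu}-\lambda_P\psi_{P,\nu}$. By (3.10), $|e_\nu|+|Te_\nu|\le C_\varepsilon\sigma w$, where
$$\sigma=\frac1w\sum_{P'\ne P\text{ of colour }c}\lambda_{P'}\tilde\omega_{P'}\le1 .$$
We claim that
$$\sigma\lesssim D^{-\gamma}\Big(\frac{\lambda_P}w+\frac w{\lambda_P}\Big)\quad\text{a.e. on }DP.\tag{3.11}$$

Fix $x\in DP$. If $x\notin DP'$ or $\rho_{P'}(x)>D$, then $\tilde\omega_{P'}(x)\lesssim D^{-\gamma}\omega_{P'}(x)$. Such cubes contribute $O(D^{-\gamma})$ to $\sigma(x)$, which is acceptable.

The remaining cubes satisfy $x\in DP'$ and $\tilde\omega_{P'}(x)\le D^{1/2}$. By the colouring, their values $\lambda_{P'}$ differ from each other, and from $\lambda_P$, by factors of at least $D^{d+2}$. Those with $\lambda_{P'}<\lambda_P$ therefore contribute at most $2D^{-d-3/2}\lambda_P/w(x)$. If one of them has $\lambda_{P'}>\lambda_P$, then $w(x)\gtrsim D^{-d-\gamma}\lambda_{P'}\ge D\lambda_P$, and (3.11) follows from $\sigma\le1$. This proves the claim.

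*The pointwise inequality.* Let $Q$ be any cube, and let $x\in Q$. Choose a dyadic $P_0\ni x_Q$ with $\ell_Q\le\ell_{P_0}<2\ell_Q$. Choose $P\in\mathcal S$ containing $P_0$ with $\lambda_P=\lambda_{P_0}$. Then $Q\subset2P$ and $\langle w\rangle_Q\approx\lambda_P\approx\langle w\rangle_P$.

If $Q'\supseteq Q$, then $Q'$ and $P$ lie in a common cube of measure $\approx\max\{|P|,|Q'|\}$. By (3.6), $\lambda_P\min\{1,|P|/|Q'|\}^{1/t}\lesssim\langle w\rangle_{Q'}$. Thus
$$\lambda_P\,\mathcal E(Q)\lesssim\mathcal M(x).\tag{3.12}$$

Let $Q^\sharp$ be either $Q$ or $RP$, so that $\langle w\rangle_{Q^\sharp}\approx\lambda_P$ with constants depending on $\varepsilon$. Then
$$\langle\sigma\rangle_{2^jQ^\sharp}\le C_\varepsilon\min\{1,2^{jd}D^{-\gamma}\}.$$
This is trivial if $2^jR>D$. Otherwise $2^jQ^\sharp\subset DP$, and it follows from (3.11), (3.6) and Lemma 3.1(3). Lemma 3.3 now gives
$$\operatorname{osc}_{Q^\sharp}([b,T]e_\nu)\le C_\varepsilon\,\Delta(D)\,M_a\mathcal M(x),\qquad\Delta(D)=\sum_{j\ge1}j2^{-j\delta}\min\{1,2^{jd}D^{-\gamma}\}^\vartheta .$$
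Note that $\Delta(D)\to0$ as $D\to\infty$.

Multiply the inequality of Lemma 3.2 by $\lambda_P$, substitute $\lambda_P\psi_{P,\nu}=h_{c,\nu}-e_\nu$, and use (3.12). Taking the supremum over $Q\ni x$, we obtain
$$\mathcal M\le C_\varepsilon\sum_{c,\nu}M([b,T]h_{c,\nu})+C\varepsilon\,\mathcal M+C_\varepsilon\Delta(D)\,M_a\mathcal M .$$
Here $C$ is independent of $\varepsilon$ and $D$, and $C_\varepsilon$ is independent of $D$.

Take $L^q$ norms, recalling that $a<q$. Choose first $\varepsilon$ small and then $D$ large. By (3.8), the last two terms can be absorbed. Hence
$$\|\mathcal M_b\phi\|_q\lesssim\|\mathcal M\|_q\lesssim\sum_{c,\nu}\|[b,T]h_{c,\nu}\|_q .$$
Dividing the $h_{c,\nu}$ by a fixed constant proves Theorem A. ∎

## 4. Proof of Theorem C

This section does not use Section 3, and all functions are real. We solve $Ju-Jv=f$; changing the sign of one component of $v$ then gives the theorem.

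The idea is to add the same large map $\Phi$ to both $u$ and $v$. Its own Jacobian cancels in the difference, while the linearised equation becomes solvable. We use four standard facts.

**(F1)** Lipschitz maps that agree on $\partial Q$ have Jacobians with the same integral over $Q$. The rows of $\operatorname{cof}\nabla\Phi$ are divergence free for Lipschitz $\Phi$.

**(F2)** On a bounded convex domain and for $1<a<\infty$, the divergence maps $W_0^{1,a}$ onto $L^a_0$, the $L^a$ functions with integral zero (Bogovskii; see [So, Lemma II.2.1.1]).

**(F3)** *Lipschitz truncation* [AF]. Let $V\in W^{1,a}_0(Q)$ be extended by zero, and let $\tau>0$. There is a Lipschitz $\tilde V$, vanishing on $\partial Q$, with $|\nabla\tilde V|\lesssim\tau$ and with $\nabla\tilde V=\nabla V$ a.e. on $\{M\nabla V\le\tau\}$. Consequently $|\nabla\tilde V|\lesssim M\nabla V$, and
$$\|\nabla\tilde V\|_a\lesssim\|\nabla V\|_a,\qquad\|\nabla(V-\tilde V)\|_1\lesssim\tau^{1-a}\|\nabla V\|_a^a .$$

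**(F4)** *Weak continuity* (cf. [Ba]). If $\nabla u_i^n\rightharpoonup\nabla u_i$ in $L^{r_i}$ for each $i$, then $Ju^n\to Ju$ as distributions.

To check the exponents in (F4), suppose that $r_1$ is the smallest. Then $1/z:=\sum_{i\ge2}1/r_i\le(1-1/d)/s<1$. The distributional Jacobian is $\operatorname{div}(u_1\xi)$, where $\xi\in L^z$ is the first row of $\operatorname{cof}\nabla u$. It equals the pointwise Jacobian if $s\ge1$ or if $u$ is Lipschitz. The minors $\xi^n$ converge weakly in $L^z$. After normalising constants, $u_1^n$ converges strongly in $L^{z'}_{\rm loc}$ by Rellich's theorem, because $1/z'>1/r_1-1/d$.

### 4.1. A map with surjective linearisation

**Lemma 4.1.** *Let $Q=(0,1)^d$. There is a Lipschitz map $\Phi:\overline Q\to\mathbb R^d$, vanishing on $\partial Q$, such that*
$$\mathcal LV:=\operatorname{cof}\nabla\Phi:\nabla V$$
*maps $W_0^{1,a}(Q;\mathbb R^d)$ onto $L_0^a(Q)$ for every $1<a<\infty$.*

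*Proof.* Define $\Phi_0:\mathbb R^d\to\mathbb R^d$ by
$$\Phi_{0,i}(x)=\operatorname{sgn}(x_i)\min\big\{|x_i|,(\tfrac92-8|x|_\infty)_+\big\}.$$
This map is continuous and piecewise affine, with finitely many polyhedral pieces. It equals $x$ for $|x|_\infty\le\frac12$ and vanishes for $|x|_\infty\ge\frac9{16}$.

Take a dyadic Whitney decomposition of $Q$, and let $P^*$ be the interior of $\frac98P$. Each $P^*$ meets boundedly many others, all of comparable size. Colour the cubes with finitely many colours $c(P)$, so that the sets $P^*$ of one colour are disjoint. Set
$$\Phi(x)=\sum_P\tau_{c(P)}\,\ell_P\,\Phi_0\Big(\frac{x-x_P}{\ell_P}\Big),$$
with real parameters $\tau_c$. This map is Lipschitz and vanishes on $\partial Q$.

At almost every point, $\nabla\Phi=\sum_c\tau_cA_c$. Each $A_c$ is one of the finitely many values of $\nabla\Phi_0$, and at least one is the identity. So only finitely many polynomials $\det(\sum_c\tau_cA_c)$ in the variables $\tau_c$ occur, and none is identically zero. Fix $(\tau_c)$ outside their zero sets. Then $\nabla\Phi$ is invertible almost everywhere.

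*Local solvability.* Finitely many hyperplanes cut $P^*$ into convex cells, on each of which $\nabla\Phi$ is a constant invertible matrix $A$. On such a cell, $\mathcal LV=\operatorname{div}((\operatorname{cof}A)^{\mathsf T}V)$. By (F2), $\mathcal L(W_0^{1,a}(P^*))$ contains all $L^a$ functions with integral zero on each cell.

Suppose two cells share a facet $\Gamma$, with normal $n$ pointing out of the first. Let $\varphi\ge0$ be a small bump centred at a relative interior point of $\Gamma$. Put $V=\varphi\,(\operatorname{cof}A)n$, where $A$ is the matrix of the first cell. The integral of $\mathcal LV$ over that cell is $|(\operatorname{cof}A)n|^2\int_\Gamma\varphi\ne0$. By (F1), its integral over the second cell is the opposite number.

Any two cells are joined by a chain of cells sharing facets. Hence $\mathcal L:W_0^{1,a}(P^*)\to L_0^a(P^*)$ is onto. Up to translation and dilation, there are only finitely many functions $\nabla\Phi|_{P^*}$. So the open mapping theorem gives solutions with $\|\nabla V\|_a\lesssim\|\mathcal LV\|_a$, uniformly in $P$.

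*Global solvability.* Given $\rho\in L^a_0(Q)$, use (F2) to write $\rho=\operatorname{div}Y$ with $Y\in W_0^{1,a}(Q)$ and $\|\nabla Y\|_a\lesssim\|\rho\|_a$. Let $\varphi_P\in C_c^\infty(P^*)$ be a partition of unity with $|\nabla\varphi_P|\lesssim1/\ell_P$. Put $\rho_P=\operatorname{div}(\varphi_PY)\in L_0^a(P^*)$. By Hardy's inequality,
$$\sum_P\|\rho_P\|_a^a\lesssim\|\rho\|_a^a+\|Y/\operatorname{dist}(\cdot,\partial Q)\|_a^a\lesssim\|\rho\|_a^a .$$
Solve $\mathcal LV_P=\rho_P$ in each $P^*$. By bounded overlap, $V=\sum_PV_P$ converges in $W_0^{1,a}(Q)$, and $\mathcal LV=\rho$. ∎

### 4.2. Solving outside a small set

Put $\theta_i=s/r_i$, so that $\sum_i\theta_i=1$. For a matrix $A$ with rows $A_i$, let
$$[A]=\max_i|A_i|^{1/\theta_i}.$$
Hadamard's inequality gives $|\det A|\le[A]$. Let $m=\max\{1,s\}$.

A family of disjoint dyadic subcubes of $Q$ *carries* $\rho\in L^1(Q)$ if $\rho$ vanishes a.e. outside their union and has integral zero on each of them. If $\mathcal B_j$ carries $\rho_j$ and $\sum_j\rho_j$ converges in $L^1$, then the maximal cubes of $\bigcup_j\mathcal B_j$ carry the sum.

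**Lemma 4.2.** *There is $L\ge2$, depending only on $d$ and the $r_i$, with the following property. Let $u,v$ be Lipschitz maps on a cube $Q$, let $\lambda>0$, and suppose that*
$$[\nabla u]\le\lambda,\qquad[\nabla v]\le\lambda,\qquad|g|\le2\lambda,\qquad\int_Q(g-Ju+Jv)=0 .$$
*Then there are Lipschitz maps $u',v'$, equal to $u,v$ on $\partial Q$, such that $[\nabla u'],[\nabla v']\le L\lambda$ and $g-Ju'+Jv'$ is carried by cubes of total measure at most $\frac12L^{-m}|Q|$.*

*Proof.* Let $\theta=\min_i\theta_i$, and fix $a$ with $a-1>m/\theta$. We will choose $0<\varepsilon\le\mu\le1$; implicit constants do not depend on them.

Multiplying the $i$-th component of a map by $c^{\theta_i}$, for every $i$, multiplies both $J$ and $[\nabla\,\cdot\,]$ by $c$. Using this and a spatial rescaling, we may assume that $Q$ is the unit cube and $\lambda=\varepsilon^{1/\theta}$. Then $|\nabla u|+|\nabla v|+|g|\lesssim\varepsilon$. Set
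$$v'=v+\Phi,\qquad u^0=u+\Phi,\qquad\rho_0=g-Ju^0+Jv' .$$
Then $|\rho_0|\le C_0\varepsilon$, and $\int\rho_0=0$ by (F1).

Suppose that we have constructed $u^j$ and $\rho_j\in L_0^a$ with $\|\rho_j\|_a\le C_0\varepsilon4^{-j}$. By Lemma 4.1, there is $V_j\in W_0^{1,a}$ with $\mathcal LV_j=\rho_j$ and $\|\nabla V_j\|_a\lesssim\varepsilon4^{-j}$. Let $\tilde V_j$ be its truncation at level $\mu2^{-j}$, and put
$$u^{j+1}=u^j+\tilde V_j,\qquad n_j=Ju^{j+1}-Ju^j-\mathcal L\tilde V_j,\qquad e_j=\mathcal L(V_j-\tilde V_j).$$
Both $\nabla u^j$ and $\nabla u^{j+1}$ are within $O(\mu)$ of $\nabla\Phi$, uniformly in $j$. Hence $|n_j|\lesssim\mu|\nabla\tilde V_j|$. By (F3),
$$\|n_j\|_a\lesssim\mu\varepsilon4^{-j},\qquad\|e_j\|_1\lesssim\mu\varepsilon4^{-j}\cdot\mu^{-a}(\varepsilon2^{-j})^{a-1}.$$

If $\varepsilon$ is small enough in terms of $\mu$, we may take the Calderón–Zygmund decomposition $e_j=\gamma_j+\beta_j$ in $Q$ at height $\mu\varepsilon4^{-j}$. Here $|\gamma_j|\le2^d\mu\varepsilon4^{-j}$, and $\beta_j$ is carried by cubes of total measure $\lesssim\mu^{-a}(\varepsilon2^{-j})^{a-1}$. Put $\rho_{j+1}=\gamma_j-n_j$. Then
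$$\rho_j-(Ju^{j+1}-Ju^j)=\beta_j+\rho_{j+1}.\tag{4.1}$$
In particular $\int\rho_{j+1}=0$. Also $\|\rho_{j+1}\|_a\lesssim\mu\varepsilon4^{-j}$. Fix $\mu$ so small that this bound is at most $C_0\varepsilon4^{-j-1}$. The induction then continues.

Since $|\nabla\tilde V_j|\lesssim2^{-j}$, the maps $u^j$ converge in $W^{1,\infty}$ to a map $u'$. Summing (4.1) gives
$$g-Ju'+Jv'=\sum_j\beta_j\quad\text{in }L^1 .$$
This sum is carried by cubes of total measure $O(\mu^{-a}\varepsilon^{a-1})$. Moreover $[\nabla u'],[\nabla v']\le C_1$, with $C_1$ independent of $\varepsilon$. Take $L=C_1\varepsilon^{-1/\theta}$. Since $a-1>m/\theta$, the total measure is at most $\frac12L^{-m}$ for small $\varepsilon$. ∎

### 4.3. The iteration

First let $f\ne0$ be elementary, with cube $Q_0$. Define $\lambda_0$ by $\lambda_0^s|Q_0|=\|f^*\|_s^s$, and put $\lambda_k=L^k\lambda_0$. We construct Lipschitz maps $u^k,v^k$, vanishing outside $Q_0$, and families $\mathcal F_k$ of dyadic subcubes of $Q_0$, such that
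$$[\nabla u^k],[\nabla v^k]\le\lambda_k\qquad\text{and}\qquad\mathcal F_k\text{ carries }f-Ju^k+Jv^k.\tag{4.2}$$
Let $U_k$ be the union of $\mathcal F_k$. Start with $u^0=v^0=0$ and $\mathcal F_0=\{Q_0\}$.

For $Q\in\mathcal F_k$, (4.2) gives $|\langle f\rangle_Q|\le2\lambda_k$. By (2.3), Lemma 4.2 applies on $Q$ to $u^k$, $v^k$ and $g=f^{Q,2\lambda_k}$, with $\lambda=\lambda_k$. Make this replacement on every $Q\in\mathcal F_k$, and leave the maps unchanged elsewhere. The changes are uniformly Lipschitz and vanish on the boundaries of disjoint cubes. So the resulting maps $u^{k+1},v^{k+1}$ are Lipschitz.

On $Q$, the function $f-g$ is carried by $\mathcal C(Q,2\lambda_k)$. Let $\mathcal F_{k+1}$ consist of the maximal cubes among these and the cubes supplied by Lemma 4.2. Then (4.2) holds for $k+1$, and
$$|U_{k+1}|\le\tfrac12L^{-m}|U_k|+2^d|\{f^*>2\lambda_k\}|.\tag{4.3}$$

Multiply by $\lambda_{k+1}^s$, sum over $0\le k\le n$, and absorb the first term using $m\ge s$. Letting $n\to\infty$ gives
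$$\sum_k\lambda_k^s|U_k|\lesssim\lambda_0^s|Q_0|+\sum_k\lambda_k^s|\{f^*>2\lambda_k\}|\lesssim\|f^*\|_s^s .$$
At step $j$ the gradients are unchanged a.e. outside $U_j$. Therefore
$$|\nabla u_i^k|^{r_i}\le[\nabla u^k]^s\le\sum_j\lambda_{j+1}^s1_{U_j},$$
and likewise for $v^k$. Hence, uniformly in $k$,
$$\|\nabla u_i^k\|_{r_i}+\|\nabla v_i^k\|_{r_i}\lesssim\|f^*\|_s^{s/r_i}.\tag{4.4}$$

Since $f$ is bounded, the last term of (4.3) vanishes for large $k$. As $m\ge1$, it follows that $\lambda_k|U_k|\to0$. Thus
$$\|f-Ju^k+Jv^k\|_1\le(\|f\|_\infty+2\lambda_k)|U_k|\to0.\tag{4.5}$$

Now let $f\in\mathcal H^s$ be arbitrary. By Lemma 2.1, (4.4) and (4.5), there are Lipschitz maps $u^n,v^n$ with $Ju^n-Jv^n\to f$ as distributions and
$$\|\nabla u_i^n\|_{r_i}+\|\nabla v_i^n\|_{r_i}\lesssim\|f\|_{\mathcal H^s}^{s/r_i}.$$
Pass to a subsequence along which the gradients converge weakly. By (F4), the limit maps satisfy $Ju-Jv=f$, with the same bounds. This proves Theorem C. ∎

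## References

[AF] E. Acerbi, N. Fusco, An approximation lemma for $W^{1,p}$ functions, in *Material Instabilities in Continuum Mechanics*, Oxford Univ. Press, 1988, 1–5.

[Al] G. Alberti, A Lusin type theorem for gradients, *J. Funct. Anal.* 100 (1991), 110–118.

[As] P. Assouad, Plongements lipschitziens dans $\mathbb R^n$, *Bull. Soc. Math. France* 111 (1983), 429–448.

[Ba] J. M. Ball, Convexity conditions and existence theorems in nonlinear elasticity, *Arch. Rational Mech. Anal.* 63 (1977), 337–403.

[CLMS] R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, Compensated compactness and Hardy spaces, *J. Math. Pures Appl.* 72 (1993), 247–286.

[CR] R. Coifman, R. Rochberg, Another characterization of BMO, *Proc. Amer. Math. Soc.* 79 (1980), 249–254.

[CRW] R. Coifman, R. Rochberg, G. Weiss, Factorization theorems for Hardy spaces in several variables, *Ann. of Math.* 103 (1976), 611–635.

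[Da] B. Davis, Hardy spaces and rearrangements, *Trans. Amer. Math. Soc.* 261 (1980), 211–233.

[GKL] A. Guerra, L. Koch, S. Lindberg, Nonlinear open mapping principles, with applications to the Jacobian equation and other scale-invariant PDEs, arXiv:2010.10497.

[H] T. Hytönen, The $L^p$-to-$L^q$ boundedness of commutators with applications to the Jacobian operator, *J. Math. Pures Appl.* 156 (2021), 351–391; arXiv:1804.11167.

[HLS] T. Hänninen, E. Lorist, J. Sinko, Weighted $L^p\to L^q$-boundedness of commutators and paraproducts in the Bloom setting, arXiv preprint, 2023.

[HLTY] T. Hytönen, K. Li, J. Tao, D. Yang, The $L^p$-to-$L^q$ compactness of commutators with $p>q$, *Studia Math.* 271 (2023).

[HOS] T. Hytönen, T. Oikari, J. Sinko, Fractional Bloom boundedness and compactness of commutators, *Forum Math.* 35 (2023).

[Ja] S. Janson, Mean oscillation and commutators of singular integral operators, *Ark. Mat.* 16 (1978), 263–270.

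[LL] J. Li, K. Li, Complex median method, arXiv:2609.28088.

[NJ] *Hardy space functions that are not Jacobians*, preprint, December 2026, arXiv:2612.11999.

[Se] S. Semmes, Bi-Lipschitz mappings and strong $A_\infty$ weights, *Ann. Acad. Sci. Fenn. Ser. A I Math.* 18 (1993), 211–248.

[So] H. Sohr, *The Navier–Stokes Equations: An Elementary Functional Analytic Approach*, Birkhäuser, 2001.

[St] E. M. Stein, *Harmonic Analysis*, Princeton Univ. Press, 1993.

[U] A. Uchiyama, The factorization of $H^p$ on the space of homogeneous type, *Pacific J. Math.* 92 (1981), 453–468.
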